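\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\last}{last}

\title{Stresses and Colin de Verdi\`ere numbers\\ of complements of bounded-degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Nevo conjectured that a graph $G$ with Colin de Verdi\`ere number $\mu(G)\le d$ has no generic stress in $\R^d$. Kotlov, Lov\'asz and Vempala conjectured that $\mu(G)+\mu(\overline G)\ge n-2$ for every $n$-vertex graph. We show that both conjectures fail by an unbounded factor: there are graphs with $\mu(G)+\mu(\overline G)=o(n)$ which are generically stressed in dimension $(1-o(1))n$. More precisely, for $1\le\Delta\le n/\log n$ we prove that the least Colin de Verdi\`ere number of an $n$-vertex graph whose complement has maximum degree at most $\Delta$ is $\Theta\bigl(n\sqrt{\log(n/\Delta)/\log n}\bigr)$. This determines the correct bounds in both conjectures up to a factor $O(\sqrt{\log\log n})$.
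\end{abstract}

\section{Introduction}

A \defn{bar-joint framework} in $\R^d$ is a finite simple graph $G=(V,E)$ together with a map $p\colon V\to\R^d$. It is \defn{generic} if the coordinates of $p$ satisfy no polynomial relation over $\mathbb Q$. A \defn{stress} is an assignment of real numbers $\omega_{uv}$ to the edges such that $\sum_{v:\,uv\in E}\omega_{uv}(p(u)-p(v))=0$ at every vertex $u$. The graph is \defn{$d$-independent} if its generic frameworks in $\R^d$ have no nonzero stress, and \defn{$d$-rigid} if their only continuous motions preserving edge lengths are isometries. By Maxwell's count, a $d$-independent graph on $n\ge d$ vertices has at most $dn-\binom{d+1}{2}$ edges.

A central aim of rigidity theory is to find the structure in a graph that forces or forbids a stress in a given dimension. In low dimensions, minors give a sufficient condition for independence. Gluck~\cite{Glu75} proved that planar graphs are $3$-independent, and Nevo~\cite{Nev07} proved that graphs with no $K_{d+2}$ minor are $d$-independent for $d\le4$. The hyperoctahedral graph $K_{2,2,2,2,2}$ shows that this fails for $d=6$.

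Nevo proposed that in general the right invariant is the Colin de Verdi\`ere number $\mu(G)$. This is a minor-monotone parameter, defined in Section~\ref{sec:prelim} as a maximum multiplicity of a second eigenvalue. The conditions $\mu\le3$ and $\mu\le 4$ characterise planar and linklessly embeddable graphs, respectively~\cite{CdV90,LS98}.

\begin{conjecture}[Nevo~\cite{Nev07}]\label{con:nevo}
If $\mu(G)\le d$, then $G$ is $d$-independent.
\end{conjecture}

This would imply the following edge bound. McCarty~\cite{McC18} proved it when $\mu(G)\le7$, when $\mu(G)\ge n-6$, and when $G$ or its complement $\overline G$ is chordal.

\begin{conjecture}[McCarty~\cite{McC18}]\label{con:mccarty}
If $G$ has $n\ge d$ vertices and $\mu(G)\le d$, then $|E(G)|\le dn-\binom{d+1}2$.
\end{conjecture}

Both statements are closely related to the graph complement conjecture, posed in 1997 by Kotlov, Lov\'asz and Vempala, who proved it for planar graphs.

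\begin{conjecture}[Kotlov, Lov\'asz and Vempala~\cite{KLV97}]\label{con:klv}
Every $n$-vertex graph $G$ satisfies $\mu(G)+\mu(\overline G)\ge n-2$.
\end{conjecture}

To our knowledge, none of the three has been settled even up to a constant factor. The best general estimates we know of come from clique minors, through the theorem of Kostochka~\cite{Kos84} and Thomason~\cite{Tho84}, and they miss the conjectured bounds by the square root of a logarithm.

A natural test is provided by graphs whose complement has small maximum degree. Their rigidity was studied by Haslegrave, Michaeli and Nixon~\cite{HMN26}, following work on minimum degree conditions in~\cite{KLM26,JLV25}. They proved that Maxwell's count gives the exact rigidity dimension when the complement has maximum degree at most two and no component $C_3$ or $C_4$. They also conjectured that maximum degree $o(n)$ in the complement gives rigidity in dimension $(1-o(1))n$. Conjecture~\ref{con:nevo} predicts that all such graphs have $\mu=(1-o(1))n$. Our main result finds the true order of magnitude, which can be much smaller. Logarithms are natural throughout.

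\begin{theorem}\label{thm:main}
There are constants $c,C>0$ such that the following hold for all sufficiently large $n$ and all integers $\Delta$ with $1\le\Delta\le n/\log n$.
\begin{enumerate}[(i)]
\item Some $n$-vertex graph $G$ with $\Delta(\overline G)\le\Delta$ satisfies
$\displaystyle \mu(G)\le Cn\sqrt{\frac{\log(n/\Delta)}{\log n}}$.
\item Every $n$-vertex graph $G$ with $\Delta(\overline G)\le\Delta$ satisfies
$\displaystyle \mu(G)\ge cn\sqrt{\frac{\log(n/\Delta)}{\log n}}$.
\end{enumerate}
\end{theorem}

The substance of the theorem is part (i). Part (ii) follows from a standard construction of clique minors. Taking $\Delta=\lfloor n/\log n\rfloor$ disproves all three conjectures.

\begin{corollary}\label{cor:stress}
For all sufficiently large $n$ there is an $n$-vertex graph $G$ with
\[
\mu(G)=O\Bigl(n\sqrt{\tfrac{\log\log n}{\log n}}\Bigr)
\]
which has more than $dn-\binom{d+1}2$ edges, and so is not $d$-independent, whenever $1\le d\le n-2n/\sqrt{\log n}$. Moreover, $G$ is $d$-rigid whenever $1\le d\le n/2-n/\log n$.
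\end{corollary}

\begin{corollary}\label{cor:complement}
There are constants $c,C>0$ such that, for all sufficiently large $n$,
\[
\frac{cn}{\sqrt{\log n}}\le\min_{|V(G)|=n}\bigl(\mu(G)+\mu(\overline G)\bigr)\le Cn\sqrt{\frac{\log\log n}{\log n}}.
\]
\end{corollary}

We also obtain nearly sharp replacements for Conjectures~\ref{con:nevo} and~\ref{con:mccarty}. Let $\mathsf d(k)$ be the least $d$ such that every graph with $\mu\le k$ is $d$-independent. Let $\mathsf e(k)$ be the supremum of $|E|/|V|$ over these graphs. The conjectures predict that both are at most $k$.

\begin{corollary}\label{cor:extremal}
There are constants $c,C>0$ such that, for all sufficiently large $k$,
\[
ck\sqrt{\frac{\log k}{\log\log k}}\le\mathsf e(k)\le\mathsf d(k)\le Ck\sqrt{\log k}.
\]
\end{corollary}

We do not know whether the factors involving $\log\log$ in the last two corollaries can be removed. Our argument relies on the sign condition in the definition of $\mu$, and so it says nothing about the versions of Conjecture~\ref{con:klv} for minimum rank.

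The main tool, Theorem~\ref{thm:corank}, is a bound on second eigenvalue multiplicity. Roughly, it says that the corank of a Colin de Verdi\`ere matrix is $O(n/L)$ if a small family of positive definite principal submatrices covers all sets of $2L$ vertices. The closest earlier results are those of Jiang, Tidor, Yao, Zhang and Zhao~\cite{JTYZZ21} and of McKenzie, Rasmussen and Srivastava~\cite{MRS21} for graphs of bounded degree. From them we take the idea of bounding multiplicity by counting closed walks after deleting a few vertices, and the emphasis on the number of distinct vertices that a walk visits. In our setting the degrees are linear and the edge weights are arbitrary, so a walk may stay in a small set for an arbitrarily long time. We therefore measure time by the number of distinct vertices visited, and not by the number of steps.

\medskip

Section~\ref{sec:prelim} records the background we need. Section~\ref{sec:corank} proves the multiplicity bound. In Section~\ref{sec:graphs} we apply it to complements of random intersection graphs and prove Theorem~\ref{thm:main}. The three corollaries are deduced in Section~\ref{sec:consequences}.

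\section{Preliminaries}\label{sec:prelim}

\subsection{Rigidity}

We need two facts about generic frameworks.

\begin{lemma}[$0$-extension; see \cite{TW85}]\label{lem:zero}
If $v$ has degree at most $d$ in $G$ and $G-v$ is $d$-independent, then $G$ is $d$-independent.
\end{lemma}

\begin{theorem}[Jord\'an, Liu and Vill\'anyi~\cite{JLV25}]\label{thm:jlv}
Every $n$-vertex graph with minimum degree at least $n/2+d-1$ is $d$-rigid.
\end{theorem}

\subsection{Colin de Verdi\`ere matrices}

A \defn{Colin de Verdi\`ere matrix} of $G=(V,E)$ is a real symmetric matrix $M$, indexed by $V$, with the following properties.
\begin{enumerate}[(M1)]
\item For distinct $u,v$, we have $M_{uv}<0$ if $uv\in E$, and $M_{uv}=0$ otherwise.
\item $M$ has exactly one negative eigenvalue, counted with multiplicity.
\item If $X$ is symmetric, $MX=0$, and $X_{uv}=0$ whenever $u=v$ or $uv\in E$, then $X=0$.
\end{enumerate}
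The \defn{Colin de Verdi\`ere number} $\mu(G)$ is the largest corank of such a matrix. See~\cite{HLS99} for a survey.

\begin{theorem}[\cite{CdV90}]\label{thm:minor}
If $H$ is a minor of $G$, then $\mu(H)\le\mu(G)$. Also, $\mu(K_m)=m-1$.
\end{theorem}

Combining this with the Kostochka--Thomason bound on the density of graphs with no $K_{k+2}$ minor gives the following.

\begin{theorem}[\cite{Kos84,Tho84}]\label{thm:kt}
There is a constant $C$ such that, for $k\ge2$, every graph with $\mu\le k$ satisfies $|E|\le Ck\sqrt{\log k}\,|V|$.
\end{theorem}

The next observation is well known.

\begin{observation}\label{obs:edges}
Every graph $G=(V,E)$ satisfies $\binom{\mu(G)+1}2\le|V|+|E|$.
\end{observation}

\begin{proof}
If $M$ has corank $\mu$, the symmetric solutions of $MX=0$ form a space of dimension $\binom{\mu+1}2$. By (M3), a solution is determined by its entries on the diagonal and on the edges.
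\end{proof}

We write $M[S]$ for the principal submatrix indexed by $S$, and regard the empty matrix as positive definite. The use of (M3) in the next proof is a standard one; compare~\cite{HLS99}.

\begin{lemma}\label{lem:anticomplete}
Let $M$ be a Colin de Verdi\`ere matrix of $G$. Let $B$ and $B'$ be sets of vertices, possibly overlapping, such that no edge has one end in $B$ and the other in $B'$. Then there is a set $X$ of at most four vertices such that $M[B\sm X]$ or $M[B'\sm X]$ is positive definite.
\end{lemma}

\begin{proof}
The matrix $M[B\cup B']$ is block diagonal, with one block for each component of $G[B\cup B']$. Call a component \emph{negative} if its block has a negative eigenvalue, and \emph{singular} if its block is positive semidefinite but not positive definite. By (M2), at most one component is negative.

We claim that at most three components are singular. Otherwise, let $f_1,\dots,f_4$ be null vectors of four singular blocks, extended by zeros. Let $\phi$ be an eigenvector for the negative eigenvalue of $M$. Choose nonzero vectors $x\in\langle f_1,f_2\rangle$ and $y\in\langle f_3,f_4\rangle$ orthogonal to $\phi$. We have $x\tp Mx=y\tp My=0$, and $M$ is positive semidefinite on the invariant subspace $\phi^\perp$, so $Mx=My=0$. Then $xy\tp+yx\tp$ contradicts (M3).

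By the Perron--Frobenius theorem, the kernel of a singular block is spanned by a positive vector. Deleting any one vertex from such a block therefore makes it positive definite. Put one vertex of each singular component into $X$. If there is a negative component consisting of one vertex, put that vertex into $X$ too. A component with at least two vertices lies in $B\sm B'$ or in $B'\sm B$. Hence one of $B\sm X$ and $B'\sm X$ meets no negative component, and its submatrix is positive definite.
\end{proof}

\subsection{Hyperbolic matrices}

Call a real symmetric matrix \defn{hyperbolic} if its off-diagonal entries are nonpositive and it has at most one negative eigenvalue. Every Colin de Verdi\`ere matrix is hyperbolic.

\begin{observation}\label{obs:delete}
If $M$ is hyperbolic and indexed by $V$, and $X\subseteq V$, then $M[V\sm X]$ is hyperbolic and $\corank M\le\corank M[V\sm X]+|X|$.
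\end{observation}

\begin{proof}
The first assertion follows by interlacing. For the second, restrict to $V\sm X$ those null vectors of $M$ which vanish on $X$.
\end{proof}

We also need a standard fact about indefinite forms, whose short proof we include.

\begin{lemma}\label{lem:real}
If $M$ is hyperbolic and $\Gamma$ is real and symmetric, then $\Gamma M$ has at most two non-real eigenvalues, counted with algebraic multiplicity.
\end{lemma}

\begin{proof}
Put $N=\Gamma M$, so that $MN=N\tp M$. Let $U$ be the sum of the complex generalised eigenspaces of $N$ for the eigenvalues with positive imaginary part. It suffices to show that $\dim U\le1$.

Let $p$ be the characteristic polynomial of $N$ on $U$, and let $\bar p$ be its complex conjugate. Then $\bar p(N)$ is invertible on $U$. So any $x\in U$ has the form $\bar p(N)y$, and
\[
x^*Mx=x^*M\bar p(N)y=(p(N)x)^*My=0.
\]
If $\dim U\ge2$, some nonzero $x\in U$ is orthogonal to the negative eigenspace of $M$. Then $x^*Mx=0$ forces $Mx=0$, and so $Nx=0$. This is impossible, as $N$ is invertible on $U$.
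\end{proof}

\section{The corank of a hyperbolic matrix}\label{sec:corank}

The aim of this section is the following bound.

\begin{theorem}\label{thm:corank}
Let $K$ and $L$ be positive integers, and let $M$ be a hyperbolic matrix indexed by an $n$-element set $V$. Suppose that there are sets $W_1,\dots,W_K\subseteq V$ such that every $M[W_k]$ is positive definite, and every set of at most $2L$ elements of $V$ lies in some $W_k$. Then
\[
\corank M\le\frac{5n}{L}+100K^5L^4.
\]
\end{theorem}

The first term has the right order. For example, the Laplacian of a disjoint union of cycles of length $2L+1$ satisfies the hypotheses with $K=2L+1$, and has corank $n/(2L+1)$.

We keep the hypotheses of Theorem~\ref{thm:corank} for the whole section, and call the elements of $V$ vertices. Each diagonal entry of $M$ is positive. After a congruence by a positive diagonal matrix, which affects neither the hypotheses nor the corank, we may assume that
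\[
M=I-A,
\]
where $A$ is symmetric and nonnegative with zero diagonal. Inequalities between matrices or vectors are entrywise, and $\rho$ denotes spectral radius.

\subsection{Stopped walks}

A \defn{walk} is a sequence $\gamma=(v_0,\dots,v_m)$ of vertices, where $m\ge0$. Its \defn{weight} is $w(\gamma)=\prod_{i=1}^mA_{v_{i-1}v_i}$, its \defn{size} is the number of distinct vertices in it, and we put $\last(\gamma)=v_m$. The walk is \defn{fresh} if $m\ge1$ and $v_m$ does not occur earlier in $\gamma$.

For $S\subseteq V$ and $1\le j\le L$, define two nonnegative matrices indexed by $S$:
\begin{itemize}
\item $\Gamma_{S,j}(u,v)$ is the total weight of the walks in $S$ from $u$ to $v$ of size at most $j$;
\item $T_{S,j}(u,v)$ is the total weight of the fresh walks in $S$ from $u$ to $v$ of size exactly $j+1$.
\end{itemize}
These sums are finite. Indeed, $M[W_k]$ is positive definite and $A\ge0$, so $\rho(A[W_k])<1$. Hence the walks in $W_k$ have finite total weight, and every walk of size at most $L+1$ lies in some $W_k$. Put
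\[
\Gamma_S=\Gamma_{S,L},\qquad T_S=T_{S,L},\qquad H_S=\sum_{j=1}^LT_{S,j}.
\]
Thus $H_S$ counts the fresh walks in $S$ of size at most $L+1$. We extend matrices and vectors by zeros when convenient. Reversing walks shows that $\Gamma_{S,j}$ is symmetric. Also $\Gamma_S\ge I$ on $S$, and $\Gamma_{S'}\le\Gamma_S$ when $S'\subseteq S$.

A \defn{stopping rule} at $u\in S$ is a set $\mathcal W$ of walks in $S$ that start at $u$ and have size at most $L$, which contains $(u)$ and is closed under taking initial segments. Its \defn{boundary} $\partial\mathcal W$ consists of the walks in $S$ which are not in $\mathcal W$ but are obtained from a member of $\mathcal W$ by appending one vertex.

\begin{lemma}\label{lem:stopping}
For every stopping rule $\mathcal W$ at $u\in S$ and every $f\in\R^S$,
\begin{equation}\label{eq:stopping}
\sum_{\gamma\in\partial\mathcal W}w(\gamma)f_{\last(\gamma)}
=f_u-\sum_{\gamma\in\mathcal W}w(\gamma)\,(M[S]f)_{\last(\gamma)}.
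\end{equation}
In particular,
\begin{equation}\label{eq:T}
T_{S,j}=I-\Gamma_{S,j}M[S]\qquad\text{for }1\le j\le L.
\end{equation}
\end{lemma}

\begin{proof}
The one-step extensions in $S$ of members of $\mathcal W$ are exactly the members of $\mathcal W\cup\partial\mathcal W$ other than $(u)$. Therefore
\[
\sum_{\gamma\in\mathcal W}w(\gamma)(A[S]f)_{\last(\gamma)}=\sum_{\gamma\in\mathcal W\cup\partial\mathcal W}w(\gamma)f_{\last(\gamma)}-f_u,
\]
which is~\eqref{eq:stopping}. For~\eqref{eq:T}, let $\mathcal W$ consist of all walks in $S$ from $u$ of size at most $j$.
\end{proof}

\subsection{Spectral radii}

Multiplying~\eqref{eq:T} on the right by $\Gamma_S$ gives, for every vector $\xi$,
\begin{equation}\label{eq:energy}
\xi\tp T_S\Gamma_S\xi+(\Gamma_S\xi)\tp M(\Gamma_S\xi)=\xi\tp\Gamma_S\xi.
\end{equation}
If $\xi\ge0$ and $S\subseteq W_k$ for some $k$, then both terms on the left are nonnegative, so each is at most $\xi\tp\Gamma_S\xi$.

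\begin{lemma}\label{lem:radius}
Every nonempty $S\subseteq V$ satisfies $\rho(T_S)\le K$.
\end{lemma}

\begin{proof}
By the Perron--Frobenius theorem there is a nonzero $\xi\ge0$ in $\R^S$ with $\xi\tp T_S=\rho(T_S)\xi\tp$. The product $T_S\Gamma_S$ counts pairs consisting of a fresh walk of size $L+1$ and a walk of size at most $L$ starting at its last vertex. Such a pair uses at most $2L$ vertices, so it lies in some $W_k$. Hence
\[
T_S\Gamma_S\le\sum_{k=1}^KT_{S\cap W_k}\Gamma_{S\cap W_k}.
\]
Applying~\eqref{eq:energy} to each $S\cap W_k$, we obtain
\[
\rho(T_S)\,\xi\tp\Gamma_S\xi=\xi\tp T_S\Gamma_S\xi\le\sum_{k=1}^K\xi\tp\Gamma_{S\cap W_k}\xi\le K\,\xi\tp\Gamma_S\xi.
\]
Since $\xi\tp\Gamma_S\xi>0$, the lemma follows.
\end{proof}

Call a nonempty set $S\subseteq V$ \defn{heavy} if $\rho(T_S)\ge2$.

\begin{lemma}\label{lem:heavy}
Any family of pairwise disjoint heavy sets has at most $K+1$ members.
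\end{lemma}

\begin{proof}
Let $S_1,\dots,S_q$ be disjoint heavy sets. For each $i$, choose a nonnegative left eigenvector $\xi_i\in\R^{S_i}$ of $T_{S_i}$ with eigenvalue $\rho(T_{S_i})$, scaled so that $\xi_i\tp\Gamma_{S_i}\xi_i=1$. Put $g_i=\Gamma_{S_i}\xi_i\ge0$. By~\eqref{eq:energy},
\[
g_i\tp Mg_i=1-\rho(T_{S_i})\le-1.
\]
For $i\ne j$ the supports of $g_i$ and $g_j$ are disjoint, so $g_i\tp Mg_j=-g_i\tp Ag_j\le0$. As $M$ is not negative definite on the plane spanned by $g_i$ and $g_j$, it follows that
\begin{equation}\label{eq:coupled}
g_i\tp Ag_j\ge1.
\end{equation}

Now put $g_{i,k}=\Gamma_{S_i\cap W_k}\xi_i$. The quantity $g_i\tp Ag_j$ is a sum of nonnegative terms, one for each pair of walks of size at most $L$ in $S_i$ and $S_j$. Each pair lies in some $W_k$, so
\begin{equation}\label{eq:covered}
g_i\tp Ag_j\le\sum_{k=1}^Kg_{i,k}\tp Ag_{j,k}.
\end{equation}
Fix $k$. The vector $\sum_ig_{i,k}$ is supported on $W_k$, where $M$ is positive definite. Using this and then~\eqref{eq:energy},
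\[
\sum_{i\ne j}g_{i,k}\tp Ag_{j,k}\le\sum_{i}g_{i,k}\tp Mg_{i,k}\le\sum_i\xi_i\tp\Gamma_{S_i\cap W_k}\xi_i\le q.
\]
Together with~\eqref{eq:coupled} and~\eqref{eq:covered}, this gives $q(q-1)\le Kq$.
\end{proof}

A bound on $\rho(T_S)$ controls all stopping rules in $S$ at once.

\begin{lemma}\label{lem:return}
Let $S\subseteq V$ be nonempty, and let $\theta\ge1$ satisfy $\theta>\rho(T_S)$. Then there is a positive vector $h\in\R^S$ with $H_Sh\le L\theta h$. Moreover, $H_S^2(v,v)\le L\theta^2$ for every $v\in S$.
\end{lemma}

\begin{proof}
Put $\xi=\sum_{i\ge0}(\theta^{-1}T_S\tp)^i\mathbf 1$ and $h=\Gamma_S\xi$. Both vectors are positive, and $T_S\tp\xi\le\theta\xi$. Transposing~\eqref{eq:T} gives
\[
M[S]h=\xi-T_S\tp\xi\ge-(\theta-1)\xi.
\]
So, by~\eqref{eq:stopping}, every stopping rule $\mathcal W$ at $u\in S$ satisfies
\begin{equation}\label{eq:super}
\sum_{\gamma\in\partial\mathcal W}w(\gamma)h_{\last(\gamma)}\le h_u+(\theta-1)(\Gamma_S\xi)_u=\theta h_u.
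\end{equation}
Taking all walks from $u$ of size at most $j$ gives $T_{S,j}h\le\theta h$. Summing over $j$ gives $H_Sh\le L\theta h$.

Next, for $u\ne v$, take all walks from $u$ of size at most $L$ that avoid $v$. The boundary of this rule contains every walk counted by $H_S(u,v)$, so~\eqref{eq:super} gives $H_S(u,v)h_v\le\theta h_u$. As $H_S(v,v)=0$, we conclude that
\[
H_S^2(v,v)=\sum_uH_S(v,u)H_S(u,v)\le\frac{\theta}{h_v}\sum_uH_S(v,u)h_u\le L\theta^2.\qedhere
\]
\end{proof}

\subsection{Closed walks}

Lemmas~\ref{lem:radius} and~\ref{lem:return} show that $\tr H_V^2=O(K^2Ln)$. We now remove the dependence on $K$, by showing that the closed walks at a typical vertex are essentially confined to a small set. Put
\[
R=6K^2L^2.
\]

\begin{lemma}\label{lem:trace}
If no set of at most $R^2+1$ vertices is heavy, then $\tr H_V^2\le5Ln$.
\end{lemma}

\begin{proof}
Write $H=H_V$. By Lemmas~\ref{lem:radius} and~\ref{lem:return}, with $\theta=2K$, there is a positive vector $h$ with $Hh\le2KLh$. Define
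\[
b(u,v)=(H+H^2)(u,v)\,\frac{h_v}{h_u}.
\]
Each row of $b$ has sum at most $2KL+4K^2L^2\le R$. For $v\in V$, put
\[
S(v)=\{v\}\cup\{y\in V:b(v,y)\ge1/R\}.
\]
Then $|S(v)|\le R^2+1$, so $S(v)$ is not heavy. Lemma~\ref{lem:return}, with $\theta=2$, gives
\begin{equation}\label{eq:inside}
H_{S(v)}^2(v,v)\le4L.
\end{equation}

The entry $H^2(v,v)$ is the total weight of the pairs $(\gamma,\gamma')$ of fresh walks of size at most $L+1$, where $\gamma$ runs from $v$ to some vertex $x$ and $\gamma'$ runs from $x$ to $v$. The pairs that stay in $S(v)$ are counted in~\eqref{eq:inside}. Consider those that visit a given vertex $y\notin S(v)$.

If $y$ lies on a fresh walk and is neither its first nor its last vertex, then cutting at the first visit to $y$ splits the walk into two fresh walks, neither of larger size. Hence the pairs with $y=x$, with $y\neq x$ on $\gamma$, and with $y\neq x$ on $\gamma'$ have total weight at most
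\[
H(v,y)H(y,v),\qquad H(v,y)H^2(y,v)\qquad\text{and}\qquad H^2(v,y)H(y,v),
\]
respectively. The sum of these three terms is at most $b(v,y)b(y,v)$, which is at most $b(y,v)/R$. Summing over $y$ and $v$,
\[
\tr H^2\le4Ln+\frac1R\sum_{y}\sum_vb(y,v)\le4Ln+n\le 5Ln.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corank}]
Take a maximal family of disjoint heavy sets, each with at most $R^2+1$ vertices, and let $X$ be its union. By Lemma~\ref{lem:heavy},
\[
|X|\le(K+1)(R^2+1)\le74K^5L^4.
\]
We may assume that $V'=V\sm X$ is nonempty. The matrix $M'=M[V']$ satisfies the hypotheses of the theorem, with the sets $W_k\cap V'$. By maximality, $V'$ contains no heavy set of at most $R^2+1$ vertices. So Lemma~\ref{lem:trace}, applied to $M'$, gives $\tr H_{V'}^2\le5Ln$.

By~\eqref{eq:T},
\[
H_{V'}=LI-\Bigl(\sum_{j=1}^L\Gamma_{V',j}\Bigr)M',
\]
and the matrix in brackets is symmetric. Thus $L$ is an eigenvalue of $H_{V'}$ with multiplicity at least $\corank M'$. By Lemma~\ref{lem:real}, at most two eigenvalues of $H_{V'}$ are non-real. Their moduli are at most $2KL$, because Lemmas~\ref{lem:radius} and~\ref{lem:return} provide a positive $h$ with $H_{V'}h\le2KLh$. Therefore
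\[
L^2\corank M'-8K^2L^2\le\tr H_{V'}^2\le5Ln.
\]
Observation~\ref{obs:delete} now gives $\corank M\le5n/L+8K^2+74K^5L^4$, which proves the theorem.
\end{proof}

\section{Complements of bounded-degree graphs}\label{sec:graphs}

\subsection{The construction}

Let $V$ be a set of $n$ vertices, and give each $x\in V$ a set of labels $Y(x)\subseteq[D]=\{1,\dots,D\}$. The \defn{disjointness graph} of this labelling joins distinct vertices $x$ and $y$ when $Y(x)\cap Y(y)=\varnothing$. We will choose the labels at random, so that the complement is a random intersection graph, similar to those of~\cite{KSS99}.

Fix a positive integer $L$, and put $\ell=2L$ and $K=D^{\ell^2}$. Let $\mathcal P$ be the set of all $K$ matrices of order $\ell\times\ell$ with entries in $[D]$. An $\ell$-tuple $(x_1,\dots,x_\ell)$ of distinct vertices \defn{misses} a set $Z\subseteq\mathcal P$ if there is no $P\in Z$ with $P_{ab}\in Y(x_a)$ for all $a,b$. The labelling is \defn{spread} if, for every $Z\subseteq\mathcal P$ with $|Z|\ge K/2$, there do not exist $K$ pairwise disjoint $\ell$-tuples that all miss $Z$.

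\begin{lemma}\label{lem:spread}
The disjointness graph $G$ of a spread labelling satisfies $\mu(G)\le5n/L+110K^5L^4$.
\end{lemma}

\begin{proof}
Let $M$ be a Colin de Verdi\`ere matrix of $G$. For $P\in\mathcal P$, let $B_P$ be the set of vertices $x$ such that $Y(x)$ contains all entries of some row of $P$. Every row of $P$ shares an entry with every column. So any $x\in B_P$ and $y\in B_{P\tp}$ have a common label, and no edge joins $B_P$ to $B_{P\tp}$.

Apply Lemma~\ref{lem:anticomplete} to each pair $B_P,B_{P\tp}$, and let $X$ be the union of the resulting sets, so that $|X|\le4K$. Put
\[
Z=\{P\in\mathcal P:M[B_P\sm X]\text{ is positive definite}\}.
\]
For every $P$, either $P$ or $P\tp$ lies in $Z$. Hence $|Z|\ge K/2$.

Let $X'$ be the set of vertices in a maximal family of disjoint $\ell$-tuples that miss $Z$. Since the labelling is spread, $|X'|\le\ell K$. Put $V'=V\sm(X\cup X')$. If $|V'|<\ell$ then $n\le8KL$ and there is nothing to prove. Otherwise, any set of at most $2L$ vertices of $V'$ extends to an $\ell$-tuple of distinct vertices of $V'$. This tuple does not miss $Z$, so it lies in $B_P$ for some $P\in Z$.

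Thus Theorem~\ref{thm:corank} applies to $M[V']$, with the sets $B_P\cap V'$ for $P\in Z$, of which there are at most $K$. By Observation~\ref{obs:delete},
\[
\corank M\le\frac{5n}L+100K^5L^4+4K+2KL.\qedhere
\]
\end{proof}

A \defn{$t$-sample} is the set of values taken by $t$ independent uniformly random elements of $[D]$.

\begin{lemma}\label{lem:hit}
Let $Z\subseteq[D]^m$ satisfy $|Z|\ge D^m/2$, and let $Y_1,\dots,Y_m$ be independent $t$-samples. Then $Y_1\times\dots\times Y_m$ is disjoint from $Z$ with probability at most $me^{-t/(4m)}$.
\end{lemma}

\begin{proof}
Put $\beta_i=1/2-i/(4m)$. Call $(z_1,\dots,z_i)\in[D]^i$ \emph{promising} if at least a proportion $\beta_i$ of its extensions to $[D]^m$ lie in $Z$. The empty sequence is promising, and a promising sequence of length $m$ lies in $Z$.

Suppose that $(z_1,\dots,z_i)$ is promising, with $i<m$. Let $p$ be the proportion of $z\in[D]$ for which $(z_1,\dots,z_i,z)$ is promising. Averaging gives $\beta_i\le p+\beta_{i+1}$, so $p\ge1/(4m)$. Hence $Y_{i+1}$ contains such a $z$ except with probability at most $e^{-t/(4m)}$. Expose the samples in order, extending a promising sequence at each step, and take a union bound.
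\end{proof}

\begin{lemma}\label{lem:random}
Let $t\ge4\ell^2\log(4\ell^2n^\ell)$. For each $x\in V$, let $Y(x)=Y_1(x)\cup\dots\cup Y_\ell(x)$, where the sets $Y_b(x)$ are mutually independent $t$-samples. Then the labelling is spread with probability at least $1/2$.
\end{lemma}

\begin{proof}
Fix $Z\subseteq\mathcal P$ with $|Z|\ge K/2$, and fix a tuple $(x_1,\dots,x_\ell)$ of distinct vertices. Apply Lemma~\ref{lem:hit} with $m=\ell^2$, using the sample $Y_b(x_a)$ for the coordinate $(a,b)$. It shows that the tuple misses $Z$ with probability at most $\ell^2e^{-t/(4\ell^2)}\le1/(4n^\ell)$. For disjoint tuples these events are independent.

There are at most $2^K$ choices of $Z$, and at most $n^{\ell K}$ choices of $K$ tuples. So the labelling fails to be spread with probability at most $2^Kn^{\ell K}(4n^\ell)^{-K}=2^{-K}$.
\end{proof}

\subsection{The two bounds}

For the rest of this section $n$ is large, $1\le\Delta\le n/\log n$, and
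\[
\alpha=\frac\Delta n,\qquad\lambda=\frac{\log n}{\log(1/\alpha)}.
\]
Then $1\le\lambda\le\log n$ and $\alpha^\lambda=1/n$. Both bounds in Theorem~\ref{thm:main} have order $n/\sqrt\lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
If $\lambda<400$, the complete graph has $\mu\le n\le20n/\sqrt\lambda$. So assume that $\lambda\ge400$, which means that $\alpha\ge n^{-1/400}$. Put
\[
L=\bigl\lfloor\sqrt\lambda/20\bigr\rfloor,\qquad\ell=2L,\qquad t=\bigl\lceil4\ell^2\log(4\ell^2n^\ell)\bigr\rceil,\qquad D=\bigl\lceil2(\ell t)^2/\alpha\bigr\rceil.
\]
Since $\ell\le\sqrt{\log n}$, we have $\ell t=O(\log^3n)$. Since $1/\alpha\ge\log n$, it follows that $D\le\alpha^{-8}$. As $\ell^2\le\lambda/100$, we obtain
\[
K=D^{\ell^2}\le\alpha^{-8\lambda/100}=n^{2/25}.
\]

Choose the labelling as in Lemma~\ref{lem:random}, and let $G$ be its disjointness graph. Given $Y(x)$, each other vertex independently shares a label with $x$ with probability at most $(\ell t)^2/D\le\alpha/2$. By Chernoff's inequality and a union bound, $\Delta(\overline G)>\alpha n$ with probability at most $ne^{-\alpha n/6}=o(1)$.

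Hence there is a spread labelling with $\Delta(\overline G)\le\Delta$. Since $L\ge\sqrt\lambda/40$, Lemma~\ref{lem:spread} gives
\[
\mu(G)\le\frac{200n}{\sqrt\lambda}+110n^{2/5}\log^2n=O\Bigl(\frac n{\sqrt\lambda}\Bigr).\qedhere
\]
\end{proof}

For the lower bound we use random branch sets, in the spirit of~\cite{BCE80,Kos84,Tho84}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Put $s=\lceil2\sqrt\lambda\rceil$ and $q=\lfloor n/s\rfloor$. Choose disjoint $s$-tuples of vertices $B_1,\dots,B_q$ uniformly at random. Call $B_i$ \emph{good} if its first vertex is adjacent to all its other vertices, and at most $4\alpha^sn$ vertices outside $B_i$ have no neighbour in $B_i$.

The first condition fails with probability at most $2s\alpha=o(1)$. The expected number of vertices outside $B_i$ with no neighbour in $B_i$ is at most $n\binom\Delta s/\binom ns\le\alpha^sn$, so the second condition fails with probability at most $1/4$. Thus $B_i$ is good with probability at least $2/3$.

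Condition on a good $B_i$, and let $j\ne i$. The probability that no edge joins $B_i$ to $B_j$ is at most
\[
\Bigl(\frac{4\alpha^sn}{n-s}\Bigr)^s\le(8\alpha^s)^s\le\alpha^{s^2/2}\le n^{-2}.
\]
So the expected number of pairs of good tuples with no edge between them is at most $1$. Discard one tuple from each such pair. For some outcome at least $2q/3-1$ good tuples remain, and these are the branch sets of a clique minor. As $s\le3\sqrt\lambda$, Theorem~\ref{thm:minor} gives $\mu(G)\ge2q/3-2\ge n/(6\sqrt\lambda)$.
\end{proof}

\section{Stresses, complements and edge density}\label{sec:consequences}

For large $n$, let $G_n$ be the graph given by Theorem~\ref{thm:main}(i) with $\Delta=\lfloor n/\log n\rfloor$. Then
\begin{equation}\label{eq:Gn}
\mu(G_n)=O\Bigl(n\sqrt{\tfrac{\log\log n}{\log n}}\Bigr)\qquad\text{and}\qquad|E(\overline{G_n})|\le\frac{n^2}{2\log n}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:stress}]
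Take $G=G_n$. If $n-d\ge2n/\sqrt{\log n}$, then $\binom{n-d}2\ge(n-d)^2/4>|E(\overline{G})|$. Hence
\[
|E(G)|>\binom n2-\binom{n-d}2=dn-\binom{d+1}2.
\]
If $d\le n/2-n/\log n$, then $G$ has minimum degree at least $n-1-n/\log n\ge n/2+d-1$, so it is $d$-rigid by Theorem~\ref{thm:jlv}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complement}]
Observation~\ref{obs:edges} and~\eqref{eq:Gn} give $\mu(\overline{G_n})=O(n/\sqrt{\log n})$. Adding the bound on $\mu(G_n)$ gives the upper bound. For the lower bound, one of $G$ and $\overline G$ has at least $n(n-1)/4$ edges, and Theorem~\ref{thm:kt} applies to it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:extremal}]
A $d$-independent graph has $|E|\le d|V|$, so $\mathsf e(k)\le\mathsf d(k)$. Conversely, suppose that $\mu(G)\le k$. By Theorem~\ref{thm:minor}, every subgraph of $G$ has a vertex of degree at most $2\mathsf e(k)$. Repeated use of Lemma~\ref{lem:zero} gives $\mathsf d(k)\le2\mathsf e(k)$, and the upper bound follows from Theorem~\ref{thm:kt}.

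For the lower bound, put $n=\bigl\lfloor\varepsilon k\sqrt{\log k/\log\log k}\bigr\rfloor$, where $\varepsilon>0$ is a small absolute constant. For large $k$, \eqref{eq:Gn} gives $\mu(G_n)\le k$ and $|E(G_n)|\ge n^2/3$. Hence $\mathsf e(k)\ge n/3$.
\end{proof}

\end{document}
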